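# The law of addition of random matrices at finite $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the law of addition of random matrices holds at finite $N$. For any two $N$ by $N$ hermitean matrices in random relative position, the number of levels of the sum above a given energy differs from the free prediction by $O(\log N)$, uniformly in the energy. A deviation $t$ beyond this size has probability at most $\exp[-ct^2/\log(eN/t)]$. The constants are absolute and nothing is assumed about the two spectra. Both the logarithm and the tail are optimal.

## 1. Introduction

In 1991 Voiculescu [1] found the large $N$ spectrum of
$$H=H_1+UH_2U^\dagger .\tag{1}$$
Here $H_1,H_2$ are hermitean, with eigenvalue distributions $\mu_1,\mu_2$, and $U$ is Haar distributed on $U(N)$. We call this case $\beta=2$. We also treat the case $\beta=1$, in which $H_1,H_2$ are real and $U$ is Haar distributed on $O(N)$.

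Zee [2] derived the answer from planar diagrams. He expressed it through the functional inverse $B$ of the Green's function $G(z)=\int d\mu(y)/(z-y)$:
$$B_{1+2}(z)=B_1(z)+B_2(z)-\frac1z .\tag{2}$$
The measure defined by (2) is the free convolution $\mu=\mu_1\boxplus\mu_2$. Pastur and Vasilchuk [3] later gave a proof by resolvents.

Equation (2) says nothing about the error at finite $N$. Let $\nu(x)$ be the number of eigenvalues of $H$ above $x$, and let $\bar\nu(x)=N\mu((x,\infty))$ be the prediction. For arbitrary spectra, Chatterjee [4] showed that $\nu(x)$ stays within $O(\sqrt{N\log N})$ of its own mean. Kargin [5] compared $\nu$ with $\bar\nu$, for deviations of at least $N$ over a power of $\log N$. He assumed bounded norms and a bounded density for $\mu$, and suggested that the latter assumption might be removable. Polynomial rates followed in [6] and, in Wasserstein distance to the mean, in [7].

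The strongest results we know of are due to Bao, Erdős and Schnelli. They bounded the error by $N^{\gamma}$, for any $\gamma>0$, on intervals where the density of $\mu$ is positive and finite [8]. They remarked there that logarithmic corrections should be attainable. In [9] they reached the whole spectrum when $\mu_1,\mu_2$ are close to suitable one-band densities with power law edges, so that $\mu$ has square root edges. Cusps, singular edges, and general spectra varying with $N$ are not covered.

In this paper we remove all assumptions on the spectra and obtain the optimal error. *There are absolute constants $c,C>0$ such that, for all $N\ge2$, all $H_1,H_2$ and all real $x$,*
$$\mathbb P\big(|\nu(x)-\bar\nu(x)|\ge t\big)\le 2\exp\Big[-\frac{c\,t^2}{\log(eN/t)}\Big].\tag{3}$$
*This holds for $0<t\le N$ if $\beta=2$, and for $C\log N\le t\le N$ if $\beta=1$. In both cases,*
$$\mathbb P\Big(\sup_x|\nu(x)-\bar\nu(x)|\ge t\Big)\le \exp\Big[-\frac{c\,t^2}{\log(eN/t)}\Big],\qquad C\log N\le t\le N.\tag{4}$$

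Write $\Delta$ for the Kolmogorov distance, the largest difference between two distribution functions, and $\mu_H$ for the eigenvalue distribution of $H$. Then (4) gives
$$\mathbb E\,\Delta(\mu_H,\mu)\le \frac{C\log N}{N}.\tag{5}$$
For $\beta=2$, (3) gives $\mathbb E|\nu(x)-\bar\nu(x)|^2\le C\log N$, in place of the variance bound $CN\log N$ of [4]. The proof occupies sections 2 to 4. In section 5 we show that (4) and (5) cannot be improved beyond the constants.

We map the real line to a circle, eliminate the rows of $U$ one at a time, and follow a single deterministic path of the spectral parameter. No stability analysis of (2) is needed, which is why no regularity enters.

Several ingredients come from earlier work. The row by row decomposition of Haar measure [10] is used in [8, 9], and was applied to the characteristic polynomial of a Haar unitary in [11]. Martingale estimates along characteristics were developed for Dyson Brownian motion and Wigner matrices in [12, 13]. The average of our elimination step is Laguerre's polar derivative, whose Möbius covariance was connected with free probability in [14].

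## 2. Adding Random Matrices

Throughout, $c$, $C$ and the constants in $O(\cdot)$ are absolute. We use two known facts.

The first is the qualitative law of addition ([1], and [15] for $\beta=1$). If $H_1,H_2$ in (1) are replaced by direct sums of $r$ copies, the averaged eigenvalue distribution of $H$ converges weakly to $\mu_1\boxplus\mu_2$ as $r\to\infty$.

The second [16] is that $\boxplus$ is weakly continuous and satisfies
$$\Delta(\mu_1\boxplus\mu_2,\rho_1\boxplus\rho_2)\le\Delta(\mu_1,\rho_1)+\Delta(\mu_2,\rho_2).\tag{6}$$

Take $H_1,H_2$ diagonal. Put $D=x-H_1$, with entries $D_j$, and $\varphi=UH_2U^\dagger$, with eigenvalues $e_i$. Then $\nu(x)$ is the number of negative eigenvalues of $D-\varphi$. For now assume $D_j\ne e_i$ for all $i,j$.

For $\operatorname{Im}s>0$ let $f_s(y)=(y-s)/(y-\bar s)$, and define the unitary matrices
$$Q=f_s(D)=\operatorname{diag}(q_1,\dots,q_N),\qquad W=f_s(\varphi)^{-1}.$$
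Multiplying out, we find
$$(D-\bar s)(1-QW)(s-\varphi)=(s-\bar s)(D-\varphi).\tag{7}$$
The leading principal minors of $1-QW$ are real analytic in $U$ and nonzero for diagonal $U$. Hence they are almost surely nonzero.

For a diagonal contraction $Q'$ with $1-Q'W$ invertible, put $L(Q')=\operatorname{tr}\log(1-Q'W)$. The eigenvalues of $1-Q'W$ lie in the open right half plane, so $L$ is continuous with the principal branch. Take the logarithm of the determinant of (7), continuing from $D=s$ through diagonal matrices with entries in the upper half plane. This gives
$$\pi\nu(x)=\operatorname{Im}L(Q)+\Theta,\qquad \Theta=\sum_j\arg(D_j-\bar s)+\sum_i\arg(s-e_i)-\frac{\pi N}2 ,\tag{8}$$
and $\Theta$ is not random.

We now switch on the $q_j$ one by one. For $|\omega|<1$ define
$$L_k(\omega)=L\big(\operatorname{diag}(q_1,\dots,q_k,\omega,\dots,\omega)\big).$$
Thus $L_0$ is deterministic and $L_N=L(Q)$. Split $W$ into blocks of sizes $k$ and $N-k$, and let $\hat Q=\operatorname{diag}(q_1,\dots,q_k)$. Schur's determinant formula gives
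$$L_k(\omega)=L_k(0)+\operatorname{tr}\log(1-\omega W_k),\qquad W_k=W_{22}+W_{21}(\hat Q^{-1}-W_{11})^{-1}W_{12}.\tag{9}$$
The matrix $W_k$ is unitary. Indeed, for $u=(\hat Q^{-1}-W_{11})^{-1}W_{12}v$ we have $W(u,v)=(\hat Q^{-1}u,W_kv)$, so $|W_kv|=|v|$. For $\beta=1$ it is also symmetric, and therefore has a real orthonormal eigenbasis.

Let $\mathcal G_k(\omega)=(W_k^\dagger-\omega)^{-1}$, so that $L_k'=-\operatorname{tr}\mathcal G_k$. Changing one diagonal entry is a rank one perturbation, and hence
$$\ell_k(\omega)\equiv L_{k+1}(\omega)-L_k(\omega)=\log\big[1-(q_{k+1}-\omega)\,\mathcal G_k(\omega)_{11}\big].\tag{10}$$
As that entry moves along the segment from $\omega$ to $q_{k+1}$, the ratio of determinants traces a segment that starts at $1$ and avoids $0$. So the logarithm in (10) is the principal one. Using the Schwarz lemma for a strip, we have
$$|\operatorname{Im}\ell_k|<\pi,\qquad (1-|\omega|^2)\,|\ell_k'(\omega)|\le4 .\tag{11}$$

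Fix an integer $M$ with $4\le M<N$. We will give up the last $M$ steps. For $0\le k\le N-M$ define
$$\omega_k=\frac1{N-k}\sum_{j=k+1}^{N-M}q_j,\qquad y_k=(1-|\omega_k|^2)\operatorname{tr}\mathcal G_k(\omega_k).\tag{12}$$
The path $\omega_k$ is deterministic and ends at $\omega_{N-M}=0$. We want to choose $s$ so that $y_0=0$, that is,
$$S\equiv\sum_i\frac1{a_i-\omega_0}=0,\qquad a_i=f_s(e_i).\tag{13}$$
This is a regularized form of the law of addition. For $M=0$ and $\omega_0=f_s(z)$, equations (12) and (13) read $G_1(x-\bar s)=G_2(z)=1/(z-\bar s)$. Calling the common value $G$, we recognize $B_1(G)+B_2(G)-1/G=x$.

*If $H_2$ has simple spectrum, (13) has a solution.* The argument resembles the construction of the conformal barycenter [17]. For $|\zeta|<1$, compose a fixed Cayley map with $z\mapsto(z-\zeta)/(1-\bar\zeta z)$. The result is some $f_s$ times a phase, and the phase does not affect (13). Regard $S$ as a continuous function of $\zeta$.

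As $|\zeta|\to1$, all but at most one of the $a_i$ lie within $o(1)$ of $-\zeta$, uniformly in the direction of $\zeta$. Also $|\omega_0|\le1-M/N$, and $\operatorname{Re}[a/(a-\omega_0)]>1/2$ when $|a|=1$. Therefore
$$\operatorname{Re}(-\zeta S)\ge\frac{N-1}2-\frac NM-o(1)>0 .$$
The vector field $\bar S$ thus points inward on a circle close to the boundary. By Brouwer's theorem it has a zero.

Sections 3 and 4 prove the following estimate, which does not need simple spectrum. *There is an absolute $\varepsilon\in(0,\frac14)$ such that, if (13) holds and*
$$\varepsilon^{-2}(\log N)^{2-\beta}\le M<N,\tag{14}$$
*then, with $\Lambda=\log(eN/M)$,*
$$\mathbb P\big(|\operatorname{Im}[L_{N-M}(0)-L_0(\omega_0)]|\ge M\big)\le5\,e^{-\varepsilon^3M^2/(4\Lambda)} .\tag{15}$$

Let us deduce (3) and (4) from it. Suppose first that $H_2$ has simple spectrum, and choose $s$ as above. Put $\nu_*=[\Theta+\operatorname{Im}L_0(\omega_0)]/\pi$. By (11), $|\operatorname{Im}[L_N-L_{N-M}(0)]|\le\pi M$. So by (8), $|\nu(x)-\nu_*|\le2M$ outside the event in (15).

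To identify the number $\nu_*$, replace $H_1,H_2$ by $r$ copies and $M$ by $rM$. List the copies of $D_1,\dots,D_{N-M}$ first. The same $s$ still solves (13), $\omega_0$ is unchanged, and $\nu_*$ is multiplied by $r$. As $r\to\infty$, condition (14) holds and the right side of (15) tends to zero. The qualitative law of addition then gives $|\bar\nu(x)-\nu_*|\le2M$, provided $x$ is not an atom of $\mu$. Hence, for $x$ outside a countable set,
$$\mathbb P\big(|\nu(x)-\bar\nu(x)|>4M\big)\le5\,e^{-\varepsilon^3M^2/(4\Lambda)} .\tag{16}$$

Any $H_2$ is the limit of a sequence with simple spectra. Let $x$ avoid the exceptional sets of this sequence and the atoms of $\mu$ and $\mathbb E\mu_H$. Then $\bar\nu(x)$ converges, $\nu(x)$ converges almost surely, and Fatou's lemma carries (16) to the limit. Both functions are right continuous, so Fatou's lemma then extends (16) to every $x$. It extends to left limits in the same way.

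Now take $M=\lfloor t/5\rfloor$, which satisfies (14) once $t\ge C(\log N)^{2-\beta}$. A bound $5e^{-u}$ on a probability implies the bound $2e^{-u/3}$, so we obtain (3) in this range. For $\beta=2$ and smaller $t$, the right side of (3) exceeds $1$ if $c$ is small.

Finally, by monotonicity, $\sup_x|\nu-\bar\nu|$ exceeds by at most $1$ the largest deviation at the $N$ quantiles of $\mu$, left limits included. A union bound costs a factor $2N$. This factor is absorbed in the exponent when $t\ge C\log N$, which gives (4).

## 3. Removing One Row

Assume (14), with $\varepsilon$ small. No constant below depends on $\varepsilon$. Fix $k<N-M$ and write
$$n=N-k,\qquad h=\omega_k-\omega_{k+1},\qquad d=q_{k+1}-\omega_{k+1}=nh,\qquad\delta=1-|\omega_{k+1}|^2 .$$

The quantity that controls everything is $R_k=(N-k)(1-|\omega_k|^2)$. Since $n\omega_k=q_{k+1}+(n-1)\omega_{k+1}$ and $|q_{k+1}|=1$, we have
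$$R_k-R_{k+1}=n(n-1)|h|^2,\qquad \sigma_k^2\equiv\frac{R_k}{R_{k+1}}-1=\frac{n|h|^2}{\delta}.\tag{17}$$
So $R_k$ decreases from $R_0\le N$ to $R_{N-M}=M$. Abbreviate $R=R_{k+1}=(n-1)\delta$ and $\sigma=\sigma_k$. From $\delta/2\le|d|\le2$ we get
$$\sigma^2\le\frac4R,\qquad |h|\le2\sigma^2,\qquad |d|^2\le2R\sigma^2,\qquad\frac{|h|}{\delta}\le\frac{\sigma}{\sqrt R}\le\frac2R .\tag{18}$$

Let $\mathbb E_k$ denote expectation given the first $k$ rows of $U$. It is the average over $U\to\operatorname{diag}(1_k,V)U$ with $V$ Haar distributed. This substitution leaves $L_k$ and $y_k$ unchanged and sends $W_k$ to $VW_kV^\dagger$. For the rest of this section suppose that $|y_k|\le\varepsilon M$, and put
$$\tau=\frac{\varepsilon M}{R},\qquad\mathcal E=\mathcal E_k=\sigma^3+R\sigma^2\tau^2 .$$
Then $1/n\le1/R\le\tau\le\varepsilon$. In particular $\sigma^2\tau$ and $|d|^2\tau^2$ are $O(\mathcal E)$.

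Let $g_1,\dots,g_n$ be the eigenvalues of $\mathcal G_k(\omega_{k+1})$. Put $m_j=\frac1n\sum g_i^j$ and $v=\frac1n\sum|g_i|^2$. Because $W_k$ is unitary,
$$|g_i|\le\frac2\delta,\qquad |hg_i|\le\frac{2\sigma}{\sqrt R},\qquad\delta|g_i|^2=1+2\operatorname{Re}(\omega_{k+1}g_i).$$
The eigenvalues of $\mathcal G_k(\omega_k)$ are $g_i/(1-hg_i)$. Their mean is $m_*=y_k/R_k$, and $|m_*|\le\tau$. Thus $|m_1|\le\tau+2|h|v\le\tau+4\tau\delta v$, while $\delta v\le1+2|m_1|$. It follows that
$$m_1=O(\tau),\qquad\delta v\le1+C\tau,\qquad\frac1n\sum|g_i|^j=O(\delta^{1-j})\quad(j=2,3,4).\tag{19}$$

Three combinations will appear:
$$\kappa=nh^2m_2,\qquad b_0=\delta d\,m_2,\qquad\Gamma=\delta h(d\,m_3-m_2).$$
By (18) and (19), $|\kappa|\le\sigma^2(1+C\tau)$, $b_0=O(1)$ and $\Gamma=O(\sigma^2)$. Expanding $m_*=m_1+hm_2+h^2m_3+O(|h|^3/\delta^3)$ and using $Rh=\delta d-\delta h$, we find
$$Rm_*=Rm_1+b_0+\Gamma+O(\mathcal E).\tag{20}$$

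We turn to the randomness. At $\omega_{k+1}$ we have $(\mathcal G_k^j)_{11}=\sum w_ig_i^j$, where the $w_i$ are the squared moduli of the components of a uniform real or complex unit vector. Write $[f]=\sum(w_i-\frac1n)f_i$. Then $\mathbb E_k[f]=0$, and
$$\mathbb E_k\big([f][f']\big)=\frac{\frac1n\sum f_if_i'-\frac1{n^2}\sum f_i\sum f_i'}{\beta n/2+1},\qquad \mathbb E_k\,e^{n[f]}\le e^{2\sum f_i^2}.\tag{21}$$
The inequality holds for real $f_i$ with $|f_i|\le\frac14$. To see it, write $w_i=\gamma_i/\sum\gamma_j$ with independent Gamma variables of shape $\beta/2$ and mean $1$. Then $\mathbb E(\gamma_i\mid w)=nw_i$, so Jensen's inequality bounds the left side by $\prod\mathbb E\,e^{(\gamma_i-1)f_i}$. Each factor is at most $e^{2f_i^2}$.

Now define
$$p=1-dm_1=1+O(\tau),\qquad b=\frac{b_0-\delta m_1}{p},\qquad\xi=\frac{d\,[g]}p,\qquad\eta=\frac{\delta\,[dg^2-g]}p .$$
Equation (10) and its derivative, at $\omega_{k+1}$, become
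$$e^{\ell_k}=p(1-\xi),\qquad-\delta\,\ell_k'=\frac{b+\eta}{1-\xi}.\tag{22}$$

Both $\xi$ and $\eta$ have the form $n[f]$ with $|f_i|\le C|hg_i|$, so that $\sum|f_i|^2\le C\sigma^2$. Put $\chi=|\xi|+|\eta|$. Applying (21) to real and imaginary parts with all choices of sign gives
$$\mathbb E_k\,e^{u\chi}\le16\,e^{Cu^2\sigma^2},\qquad0\le u\le c\sqrt R/\sigma .\tag{23}$$
Since $R$ is large, $u=1/\sigma$ is allowed. Hence $\mathbb E_k\chi^j\le C\sigma^j$ for $j\le3$. The first formula in (21) gives
$$\mathbb E_k\,\xi^2=\tfrac2\beta\kappa+O(\mathcal E),\qquad\mathbb E_k\,\xi\eta=\tfrac2\beta\Gamma+O(\mathcal E).\tag{24}$$

Let $Z_1=\operatorname{Im}(\ell_k-\log p)$ and $Z_2=-\delta\ell_k'-b$. By (11) both are $O(1)$, whatever the value of $\chi$. For $\chi\le\frac12$ we may expand (22). So, without any restriction on $\chi$,
$$|Z_1|+|Z_2|\le C\chi,\qquad Z_1=-\operatorname{Im}\big(\xi+\tfrac12\xi^2\big)+O(\chi^3),\qquad Z_2=(b\xi+\eta)(1+\xi)+O(\chi^3).\tag{25}$$

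The first increment we need is $X_k=\operatorname{Im}[L_{k+1}(\omega_{k+1})-L_k(\omega_k)]$. By (9), $L_k(\omega_k)-L_k(\omega_{k+1})=\sum\log(1-hg_i)$. Hence
$$X_k=Z_1+\operatorname{Im}\big(\log p+dm_1+\tfrac12\kappa\big)+O(\sigma^3)=Z_1+\tfrac12\operatorname{Im}\kappa+O(\mathcal E).$$

The second is $y_{k+1}=-\delta L_{k+1}'(\omega_{k+1})=n\delta m_1+b+Z_2$. Expanding $1/p$ gives $b=b_0-\delta m_1+b_0dm_1+O(|d|^2\tau^2)$. Since $b_0d=n\delta\kappa$, we obtain with (20)
$$n\delta m_1+b=(1+\kappa)Rm_1+b_0+O(\mathcal E)=(1+\kappa)Rm_*-\kappa b_0-\Gamma+O(\mathcal E).$$
Finally $Rm_*=y_k/(1+\sigma^2)$ and $b=b_0+O(\tau)$. Taking expectations with (24) and (25), we arrive at
$$\mathbb E_kX_k=\Big(\frac12-\frac1\beta\Big)\operatorname{Im}\kappa+O(\mathcal E),\tag{26}$$
$$\mathbb E_k\,y_{k+1}=\frac{1+\kappa}{1+\sigma^2}\,y_k+\Big(\frac2\beta-1\Big)(\kappa b_0+\Gamma)+O(\mathcal E).\tag{27}$$

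For $\beta=2$ the drifts of order $\sigma^2$ cancel. For both values of $\beta$, the factor multiplying $y_k$ does not amplify. To make this precise, replace $\kappa$ in that factor by the nearest number of modulus at most $\sigma^2$. This costs $O(\sigma^2\tau|y_k|)=O(\mathcal E)$. The new factor $\lambda_k$ depends only on the first $k$ rows and satisfies $|\lambda_k|\le1$.

It remains to control the fluctuations, which are $X_k-\mathbb E_kX_k=Z_1-\mathbb E_kZ_1$ and $y_{k+1}-\mathbb E_ky_{k+1}=Z_2-\mathbb E_kZ_2$. Let $Z$ be the real part of either one multiplied by a fixed phase. Then $|Z|\le C(\chi+\sigma)$, and we claim that
$$\mathbb E_k\,e^{\theta Z}\le e^{C\theta^2\sigma^2},\qquad 0\le\theta\le cM .$$
For $\theta\sigma\ge1$ this follows directly from (23), because $\sqrt R/\sigma\ge M/2$. For $\theta\sigma\le1$, use $e^{\theta Z}\le1+\theta Z+\theta^2\sigma^2e^{|Z|/\sigma}$ and then (23).

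In summary, suppose $|y_k|\le\varepsilon M$, and let $Y$ be either $X_k$ or $y_{k+1}-\lambda_ky_k$. For every real $\alpha$ and $0\le\theta\le cM$,
$$\mathbb E_k\exp\big[\theta\operatorname{Re}(e^{i\alpha}Y)\big]\le e^{A_k},\qquad A_k=C\theta^2\sigma_k^2+C\theta\big[\mathcal E_k+(2-\beta)\sigma_k^2\big].\tag{28}$$
The numbers $A_k$ are deterministic.

## 4. Summing the Steps

We have $1+\sigma_k^2=R_k/R_{k+1}$ and $\sigma_k^2\le1$. Comparing with the increments of $\log R_k$, $R_k^{-1}$ and $R_k^{-1/2}$, which telescope, we obtain
$$\sum_k\sigma_k^2\le2\log\frac NM,\qquad\sum_k\frac{\sigma_k^2}{R_{k+1}}\le\frac2M,\qquad\sum_k\sigma_k^3\le2\sum_k\frac{\sigma_k^2}{\sqrt{R_{k+1}}}\le\frac8{\sqrt M}.\tag{29}$$
All trace of the two spectra has disappeared from these bounds. By (14) they give $\sum\mathcal E_k\le C\varepsilon^2M$ and $(2-\beta)\sum\sigma_k^2\le2\varepsilon^2M$.

Choose $\theta=\varepsilon^2M/\Lambda$, which is allowed in (28) for small $\varepsilon$. Then $\sum A_k\le C\theta\varepsilon^2M$. We now fix $\varepsilon$ so small that
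$$\sum_kA_k\le\tfrac14\theta\varepsilon M .$$

Let $T$ be the first $k$ with $|y_k|>\varepsilon M$, or $T=N-M$ if there is none. Introduce
$$I(y)=\frac1{2\pi}\int_0^{2\pi}\exp\big[\theta\operatorname{Re}(e^{i\alpha}y)\big]\,d\alpha .$$
This is an increasing function of $|y|$, with $I(0)=1$ and $I(y)\ge\frac13e^{\theta|y|/2}$. On the event $k<T$, (28) gives
$$\mathbb E_kI(y_{k+1})\le e^{A_k}I(\lambda_ky_k)\le e^{A_k}I(y_k).$$
Since $y_0=0$, we get $\mathbb E\,I(y_T)\le e^{\theta\varepsilon M/4}$. Therefore
$$\mathbb P(|y_T|>\varepsilon M)\le3e^{-\theta\varepsilon M/4}.$$
In the same way, $\mathbb E\exp(\pm\theta\sum_{k<T}X_k)\le e^{\theta\varepsilon M/4}$, so that
$$\mathbb P\Big(\Big|\sum_{k<T}X_k\Big|\ge M\Big)\le2e^{-\theta\varepsilon M/4}.$$
If $|y_T|\le\varepsilon M$, then $T=N-M$ and $\sum_{k<T}X_k=\operatorname{Im}[L_{N-M}(0)-L_0(\omega_0)]$. This proves (15), and with it (3) and (4).

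## 5. The Bound at Work

We begin with an example that shows optimality. Let $N=2n$ and let $H_1,H_2$ be projections of rank $n$. The eigenvalues of $H$ are $1\pm\sqrt{u_i}$, where the $u_i\in[0,1]$ have the Jacobi density [18]
$$P(u)\propto\prod_{i<j}|u_i-u_j|^\beta\prod_i[u_i(1-u_i)]^{\beta/2-1}.\tag{30}$$
In the variable $u$, the prediction of (2) is the density $1/(\pi\sqrt{u(1-u)})$.

For $\beta=2$, Theorem 1.1 of Dai and Lu [19] states for this ensemble that $\sup_x|\nu-\bar\nu|/\log N\to1/\pi$ in probability. So the logarithm in (4) and (5) is necessary. It is also necessary for $\beta=1$. Indeed, superpose independent $\beta=1$ ensembles (30) of sizes $n$ and $n+1$. The even numbered points form the $\beta=2$ ensemble of size $n$ [20], so one of the two must have expected deviation of order $\log N$.

The tail is optimal too. We show that, for $x=1+1/\sqrt2$ and both values of $\beta$,
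$$\mathbb P\big(\nu(x)-\bar\nu(x)\ge t\big)\ge\exp\Big[-\frac{C\,t^2}{\log(eN/t)}\Big],\qquad C\log N\le t\le cN .\tag{31}$$
We use the two-sided shift familiar from proofs of the Mermin–Wagner theorem [21]. Put
$$a=\frac{2\pi t}N,\qquad\Lambda'=\log\frac1{8a}\ge1,\qquad r(u)=\max\big(|u-\tfrac12|,2a\big),\qquad\psi(u)=\frac a{\Lambda'}\log_+\frac1{4r(u)} .$$
Since $|\psi'|\le\frac12$, the maps $T_\pm(u)=u\pm\psi(u)$ are increasing bijections of $[0,1]$.

Let $\Omega$ be the event $\sup|\nu-\bar\nu|\le t$. By (4) it has probability at least $\frac12$. On $\Omega$, at least $n/2+2na/\pi-t=n/2+t$ of the $u_i$ exceed $\frac12-a$. Since $T_+(\frac12-a)=\frac12$, the image $T_+\Omega$ lies in the event (31).

Let $\psi_{ij}=(\psi(u_i)-\psi(u_j))/(u_i-u_j)$ and $\psi_{ii}=\psi'(u_i)$. Group the points according to $2^la\le r(u_i)<2^{l+1}a$. There are $O(\Lambda')$ groups, and on $\Omega$ the $l$th has $O(2^lt)$ points. For points in groups $l\le l'$ we have $|\psi_{ij}|\le C(1+l'-l)2^{-l'}/\Lambda'$. Hence $\sum_{i,j}\psi_{ij}^2\le Ct^2/\Lambda'$ on $\Omega$.

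Put $P_\pm(u)=P(T_\pm u)\prod T_\pm'(u_i)$. The one-body weight in (30) is log-convex, so on $\Omega$
$$\frac{P_+P_-}{P^2}\ge\prod_i(1-\psi_{ii}^2)\prod_{i<j}(1-\psi_{ij}^2)^\beta\ge e^{-Ct^2/\Lambda'} .$$
The Cauchy–Schwarz inequality now gives $\mathbb P(T_+\Omega)\,\mathbb P(T_-\Omega)\ge\frac14e^{-Ct^2/\Lambda'}$, which proves (31).

Next we return to the setting of [2]. Let $H=\varphi_1+\varphi_2$, with $\varphi_1,\varphi_2$ independent and the law of $\varphi_2$ invariant under conjugation. This includes the weights $e^{-N\operatorname{tr}V_\alpha(\varphi_\alpha)}$ with any number of cuts, as well as a deterministic $\varphi_1$. Replace $\varphi_2$ by $U\varphi_2U^\dagger$ and condition on $\varphi_1,\varphi_2$. Then (5) and (6) give, for any probability measures $\rho_1,\rho_2$,
$$\mathbb E\,\Delta(\mu_H,\rho_1\boxplus\rho_2)\le\mathbb E\,\Delta(\mu_{\varphi_1},\rho_1)+\mathbb E\,\Delta(\mu_{\varphi_2},\rho_2)+\frac{C\log N}N .\tag{32}$$

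The Green's function is controlled as well. Integration by parts bounds its error by $\pi\Delta(\mu_H,\mu)/\operatorname{Im}z$. By (4), for each $A>0$, with probability at least $1-N^{-A}$,
$$\Big|\frac1N\operatorname{tr}\frac1{z-H}-G_{1+2}(z)\Big|\le\frac{C_A\log N}{N\operatorname{Im}z}\qquad\text{for all }\operatorname{Im}z>0 .\tag{33}$$

## 6. Energy Bands

Let $E_1\le\dots\le E_N$ be the levels of $H$. Let $\bar E_j$ be the smallest $x$ with $\mu((-\infty,x])\ge j/N$, and set $\bar E_j=-\infty$ for $j\le0$ and $\bar E_j=+\infty$ for $j>N$. Take $t=\lceil C_A\log N\rceil$ in (4). With probability at least $1-N^{-A}$,
$$\bar E_{j-t}\le E_j\le\bar E_{j+t}\qquad\text{for all }j.\tag{34}$$
On the same event every band contains the predicted number of levels up to $2t$, however narrow the bands or the gaps.

Consider the two-band model of [2], in which $H_1$ has eigenvalues $\pm\epsilon$ with equal multiplicity. We replace the Gaussian perturbation by $UH_2U^\dagger$, for any $H_2$ whose spectrum is within Kolmogorov distance $O(\log N/N)$ of the semicircle law. By (6), the bound (34) then holds, with a larger constant, for the quantiles of the limiting density.

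The bands touch at $\epsilon=1$. There (2) reduces to $z=\zeta^3/(\zeta^2-1)$ with $\zeta=z-G$, so the density is comparable to $|x|^{1/3}$ near the origin. Equation (34) locates the levels in a fixed neighborhood of the origin to within
$$|E_j-\bar E_j|=O\big((\log N/N)^{3/4}\big).\tag{35}$$
Up to the logarithm this is the level spacing at the cusp. Rigidity at a cusp was known for matrices with independent entries [22], but this point lies outside the scope of [8, 9].

The bound does have limits. It does not exclude a few levels inside a gap, and it says nothing about individual entries of the resolvent. Under their assumptions, [8, 9] control such entries and [9] excludes outliers. We have also not proved (3) for $\beta=1$ when $t$ is below $C\log N$.

## 7. Non-abelian Central Limit Theorem

Let $\varphi_i=U_iH_0U_i^\dagger$, $i=1,\dots,K$, with independent Haar matrices $U_i$. Normalize by $\operatorname{tr}H_0=0$ and $\operatorname{tr}H_0^2=N$, and put $M_4=\frac1N\operatorname{tr}H_0^4$. It is shown in [2] that, taking $N\to\infty$ first and then $K\to\infty$, the spectrum of $\varphi_T=K^{-1/2}\sum\varphi_i$ approaches the semicircle law $\rho_{sc}$.

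We can now give a bound at finite $N$ and $K$. Applying (32) $K-1$ times puts $\mu_{\varphi_T}$ within mean distance $CK\log N/N$ of the rescaled $K$-fold free convolution of $\mu_{H_0}$. By the free Berry–Esseen theorem of Chistyakov and Götze [23], that convolution is within Kolmogorov distance $C\sqrt{M_4/K}$ of $\rho_{sc}$. Therefore
$$\mathbb E\,\Delta(\mu_{\varphi_T},\rho_{sc})\le C\Big(\sqrt{\frac{M_4}K}+\frac{K\log N}N\Big).\tag{36}$$
For bounded $M_4$, the semicircle thus emerges whenever $K\to\infty$ with $K=o(N/\log N)$. We do not claim that the dependence on $K$ in the second term is optimal.
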